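# Three-manifolds from the point of view of configuration spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ and $N$ be closed orientable 3-manifolds. We prove that they are diffeomorphic if their configuration spaces of $k$ points, ordered or unordered, are homotopy equivalent for a single $k\ge2$. We also prove that a homotopy equivalence $M\to N$ is homotopic to a diffeomorphism if and only if it lifts to the second Taylor approximation $T_2\operatorname{emb}(M,N)$ of manifold calculus. The tools are a cup product invariant of the spherical summands and a rigidity theorem for the linking spheres of the diagonal.

## 0 Introduction

Manifold calculus [17] approximates a space of smooth embeddings $\operatorname{emb}(M,N)$ by a tower of spaces $T_k\operatorname{emb}(M,N)$, built from configurations of at most $k$ points in $M$ and $N$. In codimension at least three the tower converges [4], [5]. In codimension zero one is asking how much of a manifold its configuration spaces remember. For surfaces the tower still converges [8]. In dimension four it cannot separate homeomorphic closed simply connected manifolds [7], and in high dimensions it does not converge in general [9]. Our subject is dimension three, where two points turn out to remember the whole manifold.

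Write $F_k(M)$ for the space of $k$-tuples of distinct points of $M$, and $B_k(M)=F_k(M)/\Sigma_k$. For closed $M$ these spaces were long expected to be homotopy invariants. Levitt [10] proved this for $F_2$ of 2-connected manifolds; see [18] for recent work on highly connected manifolds. Longoni and Salvatore [11] refuted the general expectation, using Massey products to separate the configuration spaces of the homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$. This raised the opposite question: does $F_2$ separate all lens spaces? Miller [13] and Evans-Lee and Saveliev [2] obtained partial results. To our knowledge the question has remained open. We answer it for all closed orientable 3-manifolds.

**0.1 Theorem.** *Let $M$ and $N$ be closed connected orientable 3-manifolds and let $k\ge2$. If $F_k(M)\simeq F_k(N)$, or if $B_k(M)\simeq B_k(N)$, then $M$ and $N$ are diffeomorphic.*

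The equivalence is only assumed to be a homotopy equivalence of spaces. It need not respect the projections to $M$ and $N$, the symmetric group, or the neighborhood of the diagonal.

The second theorem is about maps. Say that $f\colon M\to N$ *lifts to $T_k$* if its component is in the image of
$$T_k\operatorname{emb}(M,N)\longrightarrow T_k\operatorname{map}(M,N)\simeq\operatorname{map}(M,N).$$
Every map between orientable 3-manifolds lifts to $T_1$, since they are parallelizable.

**0.2 Theorem.** *A homotopy equivalence between closed connected orientable 3-manifolds is homotopic to a diffeomorphism if and only if it lifts to $T_2$.*

Here is the idea. By geometrization, what a homotopy equivalence can forget is the representations defining the spherical summands. A cyclic subgroup of such a summand rotates two orthogonal planes, and so acquires two cyclic orders. We find a cup product in a cover of $F_2$ which records how chords cross in these two orders, and this recovers the representation. To read off the cup product one must know the linking spheres of the diagonal and its translates. A lift to $T_2$ supplies them. An arbitrary homotopy equivalence of configuration spaces does not, and so we characterize the linking spheres intrinsically. For infinite fundamental groups we use their stabilizers, and for lens spaces we use Whitehead products.

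The Whitehead products of section 4 are dual to the Massey products of [11], and the use of quaternions there goes back to that paper. The invariant of section 2 appears to be a form of the Dennis trace of Reidemeister torsion, which Naef [14] and Naef and Safronov [15] found in the string coproduct. We neither prove nor use this identification.

We make no claim about higher homotopy groups of the tower or about nonorientable manifolds. Homotopy invariance for simply connected manifolds of higher dimension is not addressed.

**Organization.** Section 1 has preliminaries, section 2 constructs the invariant, and section 3 proves 0.2. Section 4 characterizes the linking spheres for lens spaces. Sections 5 and 6 prove 0.1 in the ordered and unordered cases.

**Convention.** From now on $M$ and $N$ are closed, connected, oriented smooth 3-manifolds, with fundamental groups $\pi$, $\pi'$ and universal covers $\tilde M$, $\tilde N$. Diffeomorphisms may reverse orientation. Coefficients are integral unless stated otherwise.

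## 1 Orbit Configuration Spaces

**1.1 Definition.** Let a group $\Gamma$ act freely and properly on a simply connected oriented 3-manifold $X$ without boundary, preserving the orientation. Let $F_k(X,\Gamma)\subset X^k$ consist of the tuples whose entries lie in distinct orbits. It is the complement of the codimension three submanifolds
$$D_{ij}^g=\{x_j=gx_i\}\qquad(i<j,\ g\in\Gamma).$$
Hence it is the universal cover of $F_k(X/\Gamma)$, with deck group $\Gamma^k$.

The *linking sphere* $a_{ij}^g\in\pi_2F_k(X,\Gamma)$ is obtained by moving $x_j$ over a small positively oriented sphere about $gx_i$. For $k=2$ we write $D^g$ and $a_g$. An element $\gamma\in\Gamma^k$ acts by
$$\gamma\cdot a_{ij}^g=a_{ij}^{\gamma_jg\gamma_i^{-1}}.$$

**1.2 Lemma.** *Let $A$ be the free abelian group on the symbols $a_{ij}^g$. There is an exact sequence of $\Gamma^k$-modules*
$$H_3(X^k)\longrightarrow A\longrightarrow\pi_2F_k(X,\Gamma)\longrightarrow\pi_2(X)^k\longrightarrow0.$$
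*If $X$ is noncompact, the first term vanishes. If $X=S^3$, the action on the first term is trivial, and $\pi_2F_2(S^3,\Gamma)=\mathbb Z[\Gamma]/\Sigma$, where $\Sigma=\sum_ga_g$.*

**Proof.** Use the homology sequence of the pair $(X^k,F_k(X,\Gamma))$ and the Hurewicz theorem. The $D_{ij}^g$ are connected and meet in codimension at least six. So the Thom isomorphism shows that the relative $H_2$ is zero and the relative $H_3$ is $A$. The first term is given by the Künneth theorem. Each factor of $S^3\times S^3$ meets every $D^g$ once, with a sign independent of $g$. ∎

**1.3 Two constructions.** Choose an invariant metric and framing on $X$, and a sufficiently small invariant positive function $\rho$. Define
$$\iota_g\colon X\times S^2\to F_2(X,\Gamma),\qquad \iota_g(u,e)=\bigl(u,\ g\exp_u(\rho(u)e)\bigr).$$
The restriction of $\iota_g$ to $S^2$ represents $a_g$. Its restriction to $X$ is denoted by $s_g$.

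The projection $\operatorname{pr}_{12}\colon F_k(X,\Gamma)\to F_2(X,\Gamma)$ has a section $\sigma$, which adds $k-2$ points close to $x_1$ along the first framing vector. It is equivariant for the homomorphism $(g,h)\mapsto(g,h,g,\dots,g)$.

**1.4 Recollections.** We use the following facts. Write $M$ as a connected sum of irreducible manifolds $M_i\ne S^3$ and copies of $S^2\times S^1$, and put $\pi_i=\pi_1M_i$.

1. Each $M_i$ is either aspherical with universal cover $\mathbb R^3$, or *spherical*: a quotient $S(V)/P$, where a finite group $P\subset SO(V)$ acts freely on the unit sphere of a 4-dimensional space $V$.
2. Any isomorphism between the fundamental groups of closed orientable aspherical 3-manifolds is induced by a diffeomorphism. Spherical 3-manifolds with isomorphic noncyclic fundamental groups are diffeomorphic.
3. An automorphism of $\pi$ whose restriction to each $\pi_i$ is conjugation by some element of $\pi$ is induced by an orientation preserving diffeomorphism.
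4. A degree one self-equivalence of $M$ inducing an inner automorphism of $\pi$ is homotopic to a diffeomorphism, namely a product of rotations along embedded spheres.

Facts (1) and (2) rest on geometrization; see [1, Chapters 1 and 2]. Fact (3) holds because the relevant generators of Fouxe-Rabinovitch [3] are realized by slides, spins and interchanges of handles [12]. Fact (4) is due to Hendriks [6]; see also [12]. Facts (3) and (4) serve only to control the homotopy class of the diffeomorphism in 0.2.

Suppose that $S(V)/P$ is a prime summand of $M$. Remove a closed ball from it and lift what remains to $\tilde M$. The result $X$ has stabilizer $P\subset\pi$, and is also the complement in $S(V)$ of an orbit of balls.

**1.5 Lemma.** *The inclusion $X\subset S(V)$ extends to a $P$-equivariant embedding $\tilde M\to S(V)$.*

**Proof.** The lifts of the connected sum spheres cut $\tilde M$ into a tree of pieces. Each piece is $S^3$, $\mathbb R^3$ or $S^2\times\mathbb R$ with a locally finite family of disjoint balls removed. So a piece with a chosen boundary sphere embeds in a 3-ball, with that sphere as the boundary, and with its other boundary spheres bounding disjoint vacant balls.

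Working outward along the tree, embed the branch attached to one boundary sphere of $X$ in the corresponding ball of $S(V)$. Extend equivariantly, using that $P$ permutes these balls freely and transitively. ∎

**1.6 Lemma.** *If $\pi$ has infinitely many ends, then $\pi_2(M)$ has no nonzero $\pi$-invariant element.*

**Proof.** An element of $\pi_2(M)=H_2(\tilde M)\cong H^1_c(\tilde M)$ is determined by its intersection numbers with proper lines joining two ends. Given such a line, choose a third end and a neighborhood of it which misses the line. The action is cocompact, so an invariant class is represented by a cycle in that neighborhood. ∎

## 2 Crossing Chords

Let $C$ be a cyclic group of order $p\ge4$, not necessarily prime. We write its character group additively, so that $-\chi$ is the conjugate of $\chi$. The first Chern class identifies this group with $H^2(C)$.

Let $C$ act on $V=\mathbb C^2$ through two faithful characters $\xi$ and $\zeta$. The underlying real representation is classified by the unordered pair $\{\pm\xi,\pm\zeta\}$. Put
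$$L=S(V)/C,\qquad F=F_2(S(V),C),\qquad Y=F/\Delta,$$
where $\Delta\subset C\times C$ is the diagonal. Then $\pi_1Y=C$ and $H^2(L)=H^2(C)$. The first projection $Y\to L$ is a bundle whose fiber is $S^3$ minus $p$ points. Since $C$ is abelian, the maps of 1.3 descend to maps $\iota_g\colon L\times S^2\to Y$ and $s_g\colon L\to Y$.

**2.1 Definition.** A faithful character $\chi$ places the elements of $C$ on a circle, so that two distinct elements span a chord. For distinct $x,y,g\in C$ put
$$t_\chi(x,y;g)=\operatorname{Im}\Bigl((\chi(g)-\chi(x))\,\overline{(\chi(g)-\chi(y))}\Bigr).$$
This is nonzero, and its sign tells on which side of the chord $xy$ the point $g$ lies. Let $n_\chi(x,y;g)$ be $1$ if the sign is positive and $0$ otherwise.

A four-element subset of $C$ can be split into two pairs in three ways. For exactly one of these pairings the two chords cross. We call it the *$\chi$-crossing pairing*.

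**2.2 Lemma.** *For distinct $x,y\in C$ there are classes $b_{xy}\in H^2(Y)$ with the following properties.*

*(a) $b_{xy}(a_x)=\eta$, $b_{xy}(a_y)=-\eta$, and $b_{xy}(a_g)=0$ for $g\ne x,y$. Here $\eta$ is a sign independent of $V$, $x$ and $y$.*

*(b) For $g\ne x,y$ we have, in $H^2(L)=H^2(C)$,*
$$s_g^*b_{xy}=n_\xi(x,y;g)\,\zeta+n_\zeta(x,y;g)\,\xi .$$

**Proof.** For $(u,v)\in F$ put $v_x=v-xu$ and $v_y=v-yu$. Using the Hermitian product of $\mathbb C^2$, define
$$\beta(u,v)=\bigl(\operatorname{Im}\langle v_x,v_y\rangle,\ \det(v_x,v_y)\bigr)\in\mathbb R\oplus\mathbb C.$$
Its squared length is $|v_x|^2|v_y|^2-(\operatorname{Re}\langle v_x,v_y\rangle)^2$. This is positive, because three distinct points of a sphere are not collinear.

The diagonal action fixes the first coordinate of $\beta$ and acts on the second through $\xi+\zeta$. So $\beta$ gives a section over $Y$ of the sphere bundle of $\mathbb R\oplus\Lambda$, where $\Lambda$ is the flat line bundle of $\xi+\zeta$. The *pole* $(1,0)$ is another section, with normal bundle $\Lambda$. Let $b_{xy}$ be the pullback under $\beta$ of the Thom class of the pole.

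For $g\ne x,y$ the map $\beta$ extends across $D^g$, so $b_{xy}(a_g)=0$. On a small sphere about $xu$, it is approximated by the linear map
$$T_{xu}S^3\to\mathbb R\oplus\mathbb C,\qquad e\mapsto\bigl(\operatorname{Im}\langle e,xu-yu\rangle,\ \det(e,xu-yu)\bigr).$$
This is an isomorphism, since a chord is not tangent to the sphere. It depends continuously on the pair $(xu,yu)$ in the connected space $F_2(S^3)$, so its degree is a universal sign $\eta$. The relation $\sum_g a_g=0$ completes (a).

For (b) we may replace $s_g$ by $u\mapsto(u,gu)$. Writing $u=(z,w)$ and $t_\chi=t_\chi(x,y;g)$, we find
$$\beta(u,gu)=\bigl(t_\xi|z|^2+t_\zeta|w|^2,\ \kappa zw\bigr),$$
where
$$\kappa=(\xi(g)-\xi(x))(\zeta(g)-\zeta(y))-(\zeta(g)-\zeta(x))(\xi(g)-\xi(y)).$$

If $t_\xi$ and $t_\zeta$ are both negative, this section misses the pole and the class is $0$. If both are positive, the section is homotopic to the pole and the class is $c_1(\Lambda)=\xi+\zeta$.

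Suppose that $t_\xi>0>t_\zeta$. The two ratios $(\chi(g)-\chi(x))/(\chi(g)-\chi(y))$, for $\chi=\xi,\zeta$, then have imaginary parts of opposite sign. Hence $\kappa\neq0$, and the section meets the pole transversely in the circle $w=0$. With its coorientation, this circle is the zero set of the section $w$ of the flat line bundle of $\zeta$. So the class is $\zeta$. The last case is symmetric. ∎

A priori (b) depends on the maps $s_g$. The next lemma shows that the cup product determines it.

**2.3 Lemma.** *Let $Z$ be a connected CW-space, and let $t\colon Z\times S^2\to Y$ be a map whose restriction to $S^2$ represents $\pm a_g$. Let $t_0$ be its restriction to $Z$. For $x,y\ne g$, the class $t_0^*b_{xy}$ is the pullback of $s_g^*b_{xy}\in H^2(C)$ along the composition $Z\xrightarrow{t_0}Y\to BC$.*

**Proof.** By 2.2(a), the classes of 2.2 span the second cohomology of the fiber of $Y\to L$. So the Leray–Hirsch theorem applies. Choose $\hat b\in H^2(Y)$ with $\hat b(a_g)=1$. Since $H^4(L)=0$, we can write
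$$\hat b\cup b_{xy}=\sum_ie_i\cup b_i,\qquad e_i\in H^2(C),\quad b_i\in H^2(Y).$$
Pull this back along $t$ and take the Künneth component in $H^2(Z)\otimes H^2(S^2)$. Since $b_{xy}(a_g)=0$, we get
$$t_0^*b_{xy}=t_0^*\Bigl(\sum_ib_i(a_g)\,e_i\Bigr).$$
The class in parentheses lies in $H^2(C)$ and does not depend on $t$. Taking $t=\iota_g$ shows that it is $s_g^*b_{xy}$. ∎

For distinct $x,y,g,h\in C$ define
$$\lambda_V(x,y;g,h):=s_g^*b_{xy}-s_h^*b_{xy}=I_\xi\,\zeta+I_\zeta\,\xi .$$
Here $I_\chi=n_\chi(x,y;g)-n_\chi(x,y;h)$ is $\pm1$ if the chords $xy$ and $gh$ cross for $\chi$, and is $0$ otherwise. Adding an element of $H^2(C)$ to $b_{xy}$ does not change $\lambda_V$.

**2.4 Lemma.** *Let $V'$ be a second such representation, with characters $\xi',\zeta'$. Suppose that $\lambda_{V'}=c\,\lambda_V$ for a unit $c\in\mathbb Z/p$.*

*(a) If $\xi\ne\pm\zeta$, then $\{\pm\xi',\pm\zeta'\}=\{\pm c\xi,\pm c\zeta\}$.*

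*(b) If $\xi=\pm\zeta$, then $V'\cong V$ as real representations.*

**Proof.** If a pairing is crossing for $\xi$ alone, the value of $\lambda_V$ on it is $\pm\zeta$. If it is crossing for $\zeta$ alone, the value is $\pm\xi$. If it is crossing for both, the value is $\pm\zeta\pm\xi$. This last value is nonzero when $\xi\ne\pm\zeta$; when $\xi=\pm\zeta$ it equals $\pm2\xi$, which is also nonzero. Thus $\lambda_V$ is nonzero precisely on the pairings that are crossing for at least one of $\xi,\zeta$. The same holds for $V'$.

Next, two faithful characters with the same crossing pairing on every four-element set agree up to sign. Indeed, the chords that cross no others are the sides of the regular $p$-gon.

In case (b) it follows that $\xi'$ and $\zeta'$ both equal $\pm\xi$. In case (a) there is a four-element set on which $\xi$ and $\zeta$ have different crossing pairings. Then $\xi'$ and $\zeta'$ have these same two crossing pairings, in some order. Comparing the values on them proves (a). ∎

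## 3 The Second Taylor Approximation

Let $\alpha\colon\pi\to\pi'$ be an isomorphism. Call a map
$$\Psi\colon F_2(\tilde M,\pi)\longrightarrow F_2(\tilde N,\pi')$$
*adapted to $\alpha$* if it is equivariant for $\alpha\times\alpha$ and $\Psi_*a_1=\pm a_1$. It need not be an equivalence.

**3.1 Proposition.** *Suppose that there is a map $\Psi$ adapted to $\alpha$. Let $S(V)/P$ and $S(V')/P'$ be prime summands of $M$ and $N$, with $\alpha(P)=P'$. Then $V\cong\alpha^*V'$ as real representations of $P$.*

**Proof.** Identify $P'$ with $P$. By character theory it suffices to compare the restrictions to a cyclic subgroup $C$. We may assume $|C|\ge5$, since smaller cyclic groups have only one free 4-dimensional real representation. Choose $C$-invariant complex structures on $V$ and $V'$ and use them to orient the spheres.

Let $X\subset S(V)$ be as in 1.5. Let $J$ be the inclusion $F_2(X,P)\to F_2(S(V),P)$, and let $\Theta$ be the composition
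$$F_2(X,P)\subset F_2(\tilde M,\pi)\xrightarrow{\ \Psi\ }F_2(\tilde N,\pi')\longrightarrow F_2(S(V'),P).$$
The last map comes from 1.5 applied to $N$. Both $J$ and $\Theta$ are $P\times P$-equivariant, and both targets have $\pi_2=\mathbb Z[P]/\Sigma$.

There is a sign $\varepsilon$ such that $\Theta_*-\varepsilon J_*$ vanishes on all the $a_g$. By 1.2 this difference factors through $\pi_2(X)\oplus\pi_2(X)$. Each summand is fixed by one factor of $P\times P$, whereas neither factor fixes a nonzero element of $\mathbb Z[P]/\Sigma$. Therefore
$$\Theta_*=\varepsilon J_*\quad\text{on }\pi_2F_2(X,P).\tag{$*$}$$

Let $Y_0$ be the quotient of $F_2(X,P)$ by the diagonal action of $C$. Then $J$ and $\Theta$ induce maps $j\colon Y_0\to Y$ and $\theta\colon Y_0\to Y'$ to the spaces of section 2 for $V$ and $V'$. By $(*)$ and 2.2(a), the classes $\theta^*b'_{xy}$ and $\varepsilon j^*b_{xy}$ agree on $\pi_2Y_0$. Since $\pi_1Y_0=C$, it follows that
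$$\theta^*b'_{xy}=\varepsilon j^*b_{xy}+e_{xy}\qquad\text{for some }e_{xy}\in H^2(C).$$

For $g\in C\smallsetminus\{x,y\}$, pull this equation back along $s_g\colon X/C\to Y_0$. Lemma 2.3 applies to both $\theta\iota_g$ and $j\iota_g$. As $H^2(C)\to H^2(X/C)$ is injective, we obtain
$$s_g^*b'_{xy}=\varepsilon\,s_g^*b_{xy}+e_{xy}\quad\text{in }H^2(C).$$
Hence $\lambda_{V'}=\varepsilon\lambda_V$, and 2.4 finishes the proof. ∎

**3.2 Theorem.** *Let $f\colon M\to N$ be a homotopy equivalence inducing $\alpha$ on fundamental groups. If there is a map adapted to $\alpha$, then $f$ is homotopic to a diffeomorphism.*

**Proof.** Orient $N$ so that $f$ has degree one. By the Kurosh subgroup theorem, we can number the irreducible summands so that $\alpha(\pi_i)$ is conjugate to $\pi'_i$. The numbers of summands $S^2\times S^1$ also agree. Let $\alpha_i\colon\pi_i\to\pi'_i$ be the resulting isomorphisms.

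The image of $[M]$ in $H_3(\pi)=\bigoplus_iH_3(\pi_i)$ is the sum of the images of the $[M_i]$. So $\alpha_i$ takes the image of $[M_i]$ to that of $[N_i]$.

If $M_i$ is aspherical, then $\alpha_i$ is induced by a diffeomorphism $h_i\colon M_i\to N_i$ by 1.4(2), and $h_i$ has degree one. If $M_i$ is spherical, then 3.1 gives an isometry $h_i$ inducing $\alpha_i$. Its degree is congruent to $1$ modulo $|\pi_i|$, and so equals $1$ if $|\pi_i|\ge3$. If $|\pi_i|=2$, we can correct the degree by a reflection of $\mathbb RP^3$.

The $h_i$ assemble to an orientation preserving diffeomorphism $h\colon M\to N$. By 1.4(3) we can modify $h$ so that it induces $\alpha$. Now apply 1.4(4) to $h^{-1}f$. ∎

**Proof of 0.2.** A diffeomorphism is an embedding, so it lifts to $T_2$. For the converse, consider the following commutative square of cofunctors on the open subsets $U\subset M$:
$$\begin{array}{ccc}\operatorname{emb}(U,N)&\longrightarrow&\operatorname{map}(F_2(U),F_2(N))\\ \downarrow&&\downarrow\\ \operatorname{map}(U,N)&\longrightarrow&\operatorname{map}(F_2(U),N\times N).\end{array}$$
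The three cofunctors other than $\operatorname{emb}(-,N)$ are polynomial of degree $\le2$ by [17, 2.4 and 7.1]. So $T_2$ leaves them unchanged up to equivalence [17, 6.1].

A lift of $f$ to $T_2$ therefore gives a map $F_2(M)\to F_2(N)$ which covers $f\times f$ up to homotopy. It lifts to an $\alpha\times\alpha$-equivariant map $\Psi$ of universal covers.

If $U$ is an open ball, then $\operatorname{emb}(U,N)\simeq T_2\operatorname{emb}(U,N)$. So the restriction of our map to $F_2(U)$ is homotopic to one induced by an embedding. It follows that $\Psi_*a_1=\pm a_h$ for some $h\in\pi'$.

If $\pi'$ is trivial or of order two, then $h$ is central. Otherwise the $a_g$ are distinct up to sign by 1.2, and $h$ is central because $a_1$ is fixed by the diagonal. Composing $\Psi$ with the deck transformation $(1,h^{-1})$ gives a map adapted to $\alpha$. Apply 3.2. ∎

## 4 Peripheral Classes

We return to the notation of section 2 and assume that $\xi\ne\pm\zeta$. This forces $p\ge5$. The module $\pi_2F=\mathbb Z[C]/\Sigma$ has many automorphisms which do not permute the $\pm a_g$. We shall see that Whitehead products single out these elements.

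**4.1 Definition.** An element $x\in\pi_2F\otimes\mathbb Q$ is *peripheral* if $[z,x]=0$ for some $z\in\pi_3F\otimes\mathbb Q$ which has nonzero image under the first projection $F\to S^3$.

The map $\iota_g$ shows that $a_g$ is peripheral. Write a general element as $x=\sum_g\mu(g)a_g$, where $\mu\colon C\to\mathbb Q$ is well defined up to a constant.

Call a four-element subset of $C$ *twisted* if its $\xi$-crossing and $\zeta$-crossing pairings differ. Its third pairing is then called *neutral*.

**4.2 Lemma.** *If $x$ is peripheral, then for every twisted set, $\mu$ is constant on at least one of the two pairs of the neutral pairing.*

**Proof.** Let the set be $\{g_1,g_2,g_3,g_4\}$, with neutral pairs $\{g_1,g_2\}$ and $\{g_3,g_4\}$. Each of these pairs is adjacent, within the set, in both cyclic orders. After relabeling we may assume that the counterclockwise orders are $(1,2,3,4)$ for $\xi$ and $(2,1,3,4)$ for $\zeta$.

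Let $E\supset F$ be the space of pairs $(u,v)\in S^3\times S^3$ with $v\ne g_iu$ for $i=1,\dots,4$. Write $a_i$ and $\mu_i$ for $a_{g_i}$ and $\mu(g_i)$. The image of $x$ in $\pi_2E\otimes\mathbb Q$ is $\sum\mu_ia_i$. We denote it again by $x$; it satisfies the condition of 4.1 in $E$.

The bundle $E\to S^3$ keeps its isomorphism class if we move the diagonal matrices $g_i$, provided that their first entries stay distinct and their second entries stay distinct. So we may take
$$g_1=(e^{-i\delta},e^{i\delta}),\quad g_2=(e^{i\delta},e^{-i\delta}),\quad g_3=(\omega,\omega),\quad g_4=(\omega^2,\omega^2),$$
with $\delta>0$ small and $\omega=e^{2\pi i/3}$.

Identify $\mathbb C^2$ with the quaternions by $(z,w)\mapsto z+wj$. Then $g_1,g_2$ are right multiplications and $g_3,g_4$ are left multiplications. After replacing the fiber coordinate $v$ by $vu^{-1}$, the deleted points over $u$ are
$$ue^{-i\delta}u^{-1},\qquad ue^{i\delta}u^{-1},\qquad\omega,\qquad\omega^2.$$

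Let $B\subset S^3$ be a round ball about $1$ which contains the first two points and misses the last two. Choose $b\in\partial B$, and define sections
$$z_0(u)=(u,b),\qquad z_1(u)=(u,ubu^{-1}).$$
The part of $E$ outside $B$ is a product, in which $z_0$ is constant. Hence $[z_0,a_3]=[z_0,a_4]=0$. The part inside $B$ becomes a product under $(u,v)\mapsto(u,u^{-1}vu)$, and there $z_1$ is constant. Hence $[z_1,a_1]=[z_1,a_2]=0$.

Both sections lie in $S^3\times\partial B$, where their difference is the Hopf map $u\mapsto ubu^{-1}$ into $\partial B$. The sphere $\partial B$ represents $y=a_1+a_2$. So rationally $z_1-z_0=\pm\frac12[y,y]$. Putting $x'=\mu_1a_1+\mu_2a_2$, we obtain
$$[z_0,x]=c\,[[y,y],x'],\qquad c=\pm\tfrac12.$$

The fiber of $E\to S^3$ is homotopy equivalent to a wedge of three 2-spheres. Its homotopy groups inject into those of $E$, since there is a section. Let $H$ be its rational $\pi_2$. Its rational $\pi_3$ is $\operatorname{Sym}^2H$. Its rational $\pi_4$ is the quotient of $\operatorname{Sym}^2H\otimes H$ by the Jacobi relations. In terms of a basis $(e_i)$ of $H$, these are the tensors $\sum_i\partial\phi/\partial e_i\otimes e_i$ with $\phi\in\operatorname{Sym}^3H$.

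Since $x$ is peripheral, $[z_0+q,x]=0$ for some $q\in\operatorname{Sym}^2H$. Thus
$$c\,y^2\otimes x'+q\otimes x$$
is such a tensor, for some cubic $\phi$. If $\mu_1\ne\mu_2$ and $\mu_3\ne\mu_4$, then $y,x',x$ is a basis of $H$. In this basis $\partial\phi/\partial y=0$ and $\partial\phi/\partial x'=cy^2$. That contradicts the equality of mixed partial derivatives. ∎

A *$\chi$-arc* is a set of elements of $C$ which are consecutive in the cyclic order given by $\chi$.

**4.3 Lemma.** *No set with $m$ elements, where $2\le m\le p-2$, is both a $\xi$-arc and a $\zeta$-arc.*

**Proof.** Use $\xi$ to identify $C$ with $\mathbb Z/p$. Then a $\xi$-arc $R$ is an interval, and a $\zeta$-arc is an arithmetic progression with some difference $d\ne\pm1$. If $R$ were both, $R\cap(R+d)$ would have $m-1$ elements. But for an interval this intersection has at most $\max(0,\,m-2,\,2m-p)\le m-2$ elements. ∎

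**4.4 Proposition.** *If $\xi\ne\pm\zeta$, every peripheral element is a rational multiple of some $a_g$.*

**Proof.** Lemma 4.2 has the following consequence for distinct $i,k,j,l\in C$.

> $(*)$ If $\{\mu(i),\mu(k)\}$ is disjoint from $\{\mu(j),\mu(l)\}$, then the chords $ik$ and $jl$ cross for $\xi$ if and only if they cross for $\zeta$.

For otherwise the four elements form a twisted set, whose neutral pairing is $\{ij\mid kl\}$ or $\{il\mid kj\}$. In either case $\mu$ is nonconstant on both pairs.

Let $S=\{g\mid\mu(g)>r\}$ for some $r\in\mathbb Q$, and suppose that $2\le|S|\le p-2$. A *run* is a maximal arc contained in $S$ or in its complement. Two elements of $S$ lie in the same run if and only if their chord crosses no chord with both ends outside $S$. The same holds with $S$ and its complement exchanged. By $(*)$, the runs for $\xi$ and for $\zeta$ coincide. By 4.3 they are all singletons. So $S$ and its complement alternate in both cyclic orders.

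Choose $\xi$-consecutive elements $i,j,k$ with $i,k\in S$. For $\xi$, the chord $ik$ separates $j$ from all other elements outside $S$. By $(*)$ it does so for $\zeta$ too. Alternation then makes $j$ adjacent to $i$ for $\zeta$, which contradicts 4.3.

Hence every such set $S$ has $0$, $1$, $p-1$ or $p$ elements. So $\mu$ is constant, except possibly at one element $g$ where it is larger and one element $h$ where it is smaller.

Suppose that both exceptions occur. By $(*)$, the chord $gh$ divides the other elements in the same way for $\xi$ and for $\zeta$. The smaller part, together with $g$ and $h$, is then an arc for both. It has between $2$ and $p-2$ elements because $p\ge5$. This again contradicts 4.3. ∎

## 5 Ordered Configuration Spaces

Suppose that $F_k(M)\simeq F_k(N)$. Passing to universal covers, we get a homotopy equivalence
$$\Phi\colon F_k(\tilde M,\pi)\longrightarrow F_k(\tilde N,\pi'),$$
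equivariant for an isomorphism $\varphi\colon\pi^k\to\pi'^k$.

**5.1 Proposition.** *If $\pi$ is finite, then $M$ and $N$ are diffeomorphic.*

**Proof.** The Krull–Remak–Schmidt theorem gives $\pi\cong\pi'$. By 1.4 we may assume that $M=S(V)/C$ and $N=S(V')/C'$ are lens spaces with groups of order $p\ge5$. If $\xi=\pm\zeta$ and $\xi'=\pm\zeta'$, both are $L(p,1)$. So by symmetry we may assume $\xi'\ne\pm\zeta'$.

We first reduce to two points. By 1.2, the nontrivial characters of $C^k$ in $\pi_2F_k(S(V),C)\otimes\mathbb C$ are the characters $\gamma\mapsto\chi(\gamma_j\gamma_i^{-1})$, with $i<j$ and $\chi$ nontrivial. Each occurs once. The kernels of those of order $p$ are the subgroups
$$\Delta_{ij}=\{\gamma\mid\gamma_i=\gamma_j\}.$$
So $\varphi$ takes these subgroups bijectively to the corresponding subgroups of $C'^k$. In particular it takes their intersection, the diagonal, to the diagonal. Say $\varphi(\Delta_{12})=\Delta'_{lm}$.

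The map $\operatorname{pr}_{12}$ induces on $\pi_2$ a surjection onto a torsion free group. After complexification it is the projection onto the sum of the nontrivial characters which are trivial on $\Delta_{12}$. The same description applies to $\operatorname{pr}_{lm}$, so $\Phi_*$ induces an isomorphism between these two quotients. Therefore
$$\Psi=\operatorname{pr}_{lm}\circ\,\Phi\circ\sigma\colon\ F_2(S(V),C)\longrightarrow F_2(S(V'),C')$$
induces an isomorphism on $\pi_2$. It is equivariant for a homomorphism $C^2\to C'^2$. This restricts to an isomorphism $\alpha$ of the diagonals, and induces an isomorphism $\bar\alpha$ of the quotients by the diagonals.

The map $\operatorname{pr}_1\Psi s_1\colon S(V)\to S(V')$ is $\alpha$-equivariant, so its degree is prime to $p$ and hence nonzero. The map $\Psi\iota_1$ now shows that $\Psi_*a_1$ is peripheral. It is also a primitive element of $\pi_2$. By 4.4 it equals $\varepsilon a_h$ for some $h$ and some sign $\varepsilon$. Composing with a deck transformation, we may assume $h=1$. Identify $C'$ with $C$ by $\bar\alpha$. Then
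$$\Psi_*a_g=\varepsilon a_g\qquad\text{for all }g\in C.$$

The induced map $\theta\colon Y\to Y'$ gives the automorphism $\alpha$ on fundamental groups. The classes $\theta^*b'_{xy}$ and $\varepsilon b_{xy}$ agree on $\pi_2$, so they differ by an element of $H^2(C)$. Applying 2.3 to the maps $\theta\iota_g$ gives
$$\alpha^*\lambda_{V'}=\varepsilon\lambda_V.$$
Here $\alpha^*$ is multiplication by a unit. By 2.4(a), with $V$ and $V'$ exchanged, the two real representations agree up to an automorphism of $C$. So $M$ and $N$ are isometric. ∎

For infinite groups the stabilizers of the linking spheres take the place of Whitehead products. In this case the module $A$ of 1.2 is a submodule of $\pi_2F_k(\tilde M,\pi)$. Write $A'$ for its counterpart for $N$.

The *FC-center* of a group consists of the elements with finitely many conjugates. If the group is torsion free, its FC-center is abelian, because torsion free groups with finite conjugacy classes are abelian. The FC-center of a nontrivial free product other than $\mathbb Z/2*\mathbb Z/2$ is trivial.

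**5.2 Lemma.** *Suppose that $\pi$ and $\pi'$ are infinite with torsion free abelian FC-centers, and that $\Phi_*A=A'$. Then $\Phi_*$ takes each linking sphere to a linking sphere, up to sign.*

**Proof.** Let $Z$ be the FC-center of $\pi$. Then $Z^k$ is the FC-center of $\pi^k$, so $\varphi$ takes it to its counterpart for $\pi'$.

For a subgroup $H\subset\pi^k$, let $A(H)\subset A$ consist of the elements with finite $H$-orbit. It is spanned by the linking spheres it contains, and it depends only on the commensurability class of $H$.

Let $H$ be the stabilizer of $a=a_{ij}^g$. A linking sphere $a_{lm}^h$ with $\{l,m\}\ne\{i,j\}$ has infinite $H$-orbit, because $H$ contains every factor of $\pi^k$ other than the $i$-th and $j$-th. The orbit of $a_{ij}^h$ is finite if and only if $g^{-1}h\in Z$. So $A(H)$ is spanned by the $Z^k$-orbit of $a$. It is free of rank one over the group ring of a quotient of $Z^k$ isomorphic to $Z$. The group ring of a torsion free abelian group has only trivial units. Hence the only generators of the $Z^k$-module $A(H)$ are the elements $\pm za$ with $z\in Z^k$.

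Choose a linking sphere $a'$ occurring in $\Phi_*a$, with stabilizer $H'$. Since $\varphi H$ fixes $\Phi_*a$, a finite index subgroup of $\varphi H$ lies in $H'$. Likewise choose a linking sphere $a''$ occurring in $\Phi_*^{-1}a'$, with stabilizer $H''$. A finite index subgroup of $\varphi^{-1}H'$ lies in $H''$.

It follows that $a''$ has finite $H$-orbit, so $a''=za$ for some $z\in Z^k$. Then $H''=zHz^{-1}$ is commensurable with $H$, since the centralizer of $z$ has finite index. Therefore $\varphi H$ and $H'$ are commensurable, and $\Phi_*$ maps $A(H)$ isomorphically onto $A'(H')$. It takes the generator $a$ to a generator, which is a linking sphere up to sign. ∎

**5.3 Proposition.** *If $M$ and $N$ are aspherical, then they are diffeomorphic.*

**Proof.** By 1.2 the modules $A$ and $A'$ are the whole second homotopy groups, so 5.2 applies. The diagonal $\pi\subset\pi^k$ is the common stabilizer of $a_{12}^1,\dots,a_{1k}^1$. Its image under $\varphi$ is therefore the common stabilizer of $k-1$ linking spheres.

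Their index pairs form a graph with $k$ vertices and $k-1$ edges. Some component of this graph is a tree, possibly a single vertex. The common stabilizer is a product over the components, and a tree contributes a factor $\pi'$. So $\pi\cong\pi'\times Q$ for some group $Q$.

If $Q$ were nontrivial, then $\pi$ would contain $\pi'\times\mathbb Z$, which has cohomological dimension four. This is impossible. So $\pi\cong\pi'$, and 1.4(2) applies. ∎

**5.4 Proposition.** *If $\pi$ is a nontrivial free product, then $M$ and $N$ are diffeomorphic.*

**Proof.** The group $\pi$ has trivial center and is directly indecomposable. Let $g$ lie in one factor of $\pi^k$, and decompose it into components for the product decomposition $\varphi^{-1}(\pi'^k)$. Each component centralizes the other factors of $\pi^k$, and so lies in the same factor as $g$. By indecomposability, each factor of $\pi^k$ is mapped into a single factor of $\pi'^k$.

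After permuting the coordinates of $F_k(N)$, we therefore have
$$\varphi=\alpha_1\times\dots\times\alpha_k$$
with isomorphisms $\alpha_i\colon\pi\to\pi'$. If $\pi=\mathbb Z/2*\mathbb Z/2$, then both manifolds are $\mathbb RP^3\#\mathbb RP^3$. Otherwise $\pi$ has infinitely many ends, which we now assume.

The stabilizer of a linking sphere projects onto every factor of $\pi^k$. By 1.6, the image of a linking sphere under $\Phi_*$ vanishes in $\pi_2(N)^k$. The same holds for $\Phi_*^{-1}$, so $\Phi_*A=A'$. Thus $\Phi_*$ induces an isomorphism
$$\pi_2(M)^k\longrightarrow\pi_2(N)^k.$$
The $i$-th summand on the left is fixed by all factors of $\pi^k$ except the $i$-th. By 1.6 again, this isomorphism is a direct sum of $k$ isomorphisms.

By 5.2, $\Phi_*$ takes linking spheres to linking spheres up to sign. It preserves their index pairs, because these record which factors fail to fix them. Composing with a deck transformation, we may assume $\Phi_*a_{12}^1=\pm a_{12}^1$. Comparing stabilizers gives $\alpha_1=\alpha_2=:\alpha$.

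Put $\Psi=\operatorname{pr}_{12}\circ\,\Phi\circ\sigma$. The difference $\sigma_*a_1-a_{12}^1$ is a combination of linking spheres with index pairs other than $(1,2)$. So $\Psi_*a_1=\pm a_1$, and $\Psi$ is adapted to $\alpha$.

The map $\operatorname{pr}_1\Psi s_1\colon\tilde M\to\tilde N$ is $\alpha$-equivariant. On $\pi_2$ it induces the first of the $k$ isomorphisms above. Since $\tilde M$ and $\tilde N$ are simply connected and have no homology above degree two, it is a homotopy equivalence. It descends to a homotopy equivalence $M\to N$ inducing $\alpha$. Apply 3.2. ∎

**Proof of 0.1 for $F_k$.** By 5.1, 5.4 and symmetry, we may assume that $\pi$ and $\pi'$ are infinite and freely indecomposable. Then each of $M$ and $N$ is either aspherical or $S^2\times S^1$. If $\pi\cong\mathbb Z$, then $\pi'^k\cong\mathbb Z^k$ forces $\pi'\cong\mathbb Z$, and both manifolds are $S^2\times S^1$. The same holds with $M$ and $N$ exchanged. The remaining case is 5.3. ∎

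## 6 Unordered Configuration Spaces

The fundamental group of $B_k(M)$ is the wreath product $W=\pi^k\rtimes\Sigma_k$, and $F_k(M)$ is the cover belonging to the subgroup $\pi^k$. The next lemma is in the spirit of P M Neumann's results on base groups of wreath products [16].

**6.1 Lemma.** *Let $\varphi\colon\pi^k\rtimes\Sigma_k\to\pi'^k\rtimes\Sigma_k$ be an isomorphism. Then either $\varphi(\pi^k)=\pi'^k$, or $k=2$ and $M$ is diffeomorphic to $N$.*

**Proof.** Let $R=\varphi^{-1}(\pi'^k)$ and assume that $R\ne\pi^k$. The two subgroups have the same finite index, so neither contains the other. For $g\in\pi$, write $g_i$ for $g$ placed in the $i$-th factor.

*The case $k\ge3$.* Some $n\in R$ moves a factor $i$ to a different factor $j$. The commutator of $n$ and $g_i$ lies in $R$. It has the form $g'_jg_i^{-1}$, with $g'$ conjugate to $g$. Since $R$ is normal, it contains $g_jg_i^{-1}$ for all $g$ and all $i\ne j$.

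So the image of $g_i$ in $W/R$ is independent of $i$. It therefore commutes with all factors and all permutations. But $W/R\cong\Sigma_k$ has trivial center. Hence $\pi^k\subset R$, a contradiction.

*The case $k=2$.* Now $R=P_1\times P_2$, with $P_1$ and $P_2$ conjugate in $W$. So each $P_i$ contains an element $n_i=(u_i,v_i)\tau$, where $\tau$ is the transposition.

Let $K=\{g\in\pi\mid(g,1)\in R\}$, a subgroup of index at most two. For $g\in K$, the commutator of $n_1$ and $(g,1)$ is
$$(g^{-1},\,v_1gv_1^{-1}).$$
It lies in $P_1$, so it commutes with $n_2$. Comparing second coordinates gives $v_2g^{-1}v_2^{-1}=v_1gv_1^{-1}$. Thus conjugation by $w=v_1^{-1}v_2$ inverts every element of $K$. Consequently $K$ is abelian. Also $w^4=1$, since $w^2\in K$.

If $\pi$ were torsion free, this would force $\pi=1$ and $R=\pi^2$. So $\pi$ is virtually abelian and has torsion. By 1.4(1), it is finite or is $\mathbb Z/2*\mathbb Z/2$.

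Suppose that $\pi$ is finite. It acts freely and orthogonally on $S^3$, so $K$ is cyclic and the only involution is the central element $-1$. If $|K|\le2$, then $\pi$ is cyclic of order $2$ or $4$. Otherwise $w$ is not central, so it has order four and lies outside $K$. Then $\pi$ is the dicyclic group of order $2|K|$.

Thus $\pi$ is $\mathbb Z/2$, $\mathbb Z/4$, a dicyclic group of order at least eight, or $\mathbb Z/2*\mathbb Z/2$. By symmetry the same is true of $\pi'$. Groups in this list are distinguished by their orders, and $|\pi|=|\pi'|$, so $\pi\cong\pi'$. By 1.4, each of these groups is the fundamental group of only one closed orientable 3-manifold. ∎

**Proof of 0.1 for $B_k$.** Apply 6.1 to the isomorphism of fundamental groups induced by an equivalence $B_k(M)\simeq B_k(N)$. Either $M$ and $N$ are diffeomorphic, or the equivalence lifts to an equivalence $F_k(M)\simeq F_k(N)$. In the second case they are diffeomorphic by section 5. ∎
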